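\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,esint,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[proposition]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ab}{\overline{\mathbf{a}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\sE}{\mathsf{E}}
\renewcommand{\L}{\mathsf{L}}
\renewcommand{\H}{\mathcal{H}^{d-1}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

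\begin{document}

\title[Large deviations on percolation clusters]{Large deviations and crack nucleation for homogenization on percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the probability that the Dirichlet energy, or the effective conductance, of a supercritical percolation network of size $N$ falls below its homogenized value. In every dimension $d\ge2$ and throughout the supercritical phase, the large deviations have speed $N^{d-1}$, and the rate is given by Griffith's variational problem for brittle fracture, with the surface tension of percolation as toughness. For affine boundary data we also obtain the exact logarithmic asymptotics of deviations of vanishing size, down to $N^{-d/(d+1)}$ times a power of $\log N$. This exponent is optimal: below it the tail is Gaussian, up to logarithms. The proofs combine Dario's corrector estimates, Pisztora's renormalization and compactness for functions of bounded variation.
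\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal summary of results}

Let $d\geq2$ and $\lambda\in(0,1]$. Attach to the bonds of $\Zd$ i.i.d.\ conductances $\a(e)\in\{0\}\cup[\lambda,1]$ such that
\[
\p:=\P[\a(e)\neq0]\in(\p_c(d),1).
\]
On large scales the operator $-\nabla\cdot\a\nabla$ behaves like $-\ab\Delta$, for a deterministic conductivity $\ab>0$. This article determines how likely it is that this approximation fails, and how it fails.

We treat two boundary value problems at once. Each is described by two open sets $U\subseteq V$ and a smooth function $g$ on $\R^d$.
\begin{itemize}
\item \emph{Dirichlet problem:} $U$ is a bounded Lipschitz domain, $V$ is a ball containing $\overline U$, and $g$ is arbitrary.
\item \emph{Effective conductance:} $U=(0,1)^d$, $V=(-1,2)\times(0,1)^{d-1}$ and $g(x)=x_1$.
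\end{itemize}
In both cases we set
\begin{equation}\label{e.EN}
E_N:=\min\Big\{N^{2-d}\sum_e\a(e)|\nabla f(e)|^2\ :\ f(x)=g(x/N)\text{ for }x\in NV\setminus NU\Big\},
\end{equation}
where the sum runs over the bonds of $NV$ with an endpoint in $NU$. In the second case, $N^{d-2}E_N$ is the conductance between two opposite faces of a cube, a quantity whose study goes back to Grimmett and Kesten~\cite{GK}. The homogenized value of $E_N$ is
\[
\overline E:=\min\Big\{\ab\int_U|\nabla u|^2\ :\ u\in H^1(V),\ u=g\text{ in }V\setminus U\Big\}.
\]

The quantitative theory of Armstrong and Dario~\cite{AD} and Dario~\cite{D} controls homogenization errors in stretched exponential moments, with a small exponent. Dario~\cite[Section 1.1]{D} pointed out that the true stochastic integrability should be governed by a surface effect, since of the order of $N^{d-1}$ closed bonds are enough to split a ball of radius $N$. We show that, for the energy, this mechanism accounts exactly for the large deviations.

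Let $\tau$ be the surface tension of percolation. It is a norm, and a closed surface of area $A$ and normal $\nu$ has probability $\exp(-(\tau(\nu)+o(1))A)$; see Section~\ref{ss.tension}. For a special function of bounded variation $u\in SBV(V)$, let $\nabla u$ be the absolutely continuous part of its derivative, $J_u$ its jump set and $\nu_u$ the normal to $J_u$. Define
\[
\D(u):=\ab\int_U|\nabla u|^2\,dx,\qquad \S(u):=\int_{J_u}\tau(\nu_u)\,d\H .
\]
Let $\mathcal A$ be the set of $u\in SBV(V)$ with $u=g$ in $V\setminus U$ and $|u|\le\sup_V|g|$, and put
\begin{equation}\label{e.I}
I(\kappa):=\min\{\S(u)\ :\ u\in\mathcal A,\ \D(u)\le\kappa\}.
\end{equation}
This is the cost of the cheapest insulating crack which lowers the energy to $\kappa$. We denote by $\mathcal M(\kappa)$ the set of minimizers. Finally, let $f_N$ be a minimizer in~\eqref{e.EN}. Its values are uniquely determined at the vertices joined to $NV\setminus NU$ by an open path in $NV$. We let $O_N$ be the set of $x\in U$ such that $\lfloor Nx\rfloor$ is such a vertex.

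\begin{theorem}[Large deviations]\label{t.macro}
For every $\kappa>0$,
\begin{equation}\label{e.macro}
\lim_{N\to\infty}N^{1-d}\log\P[E_N\le\kappa]=-I(\kappa),
\end{equation}
and $0<I(\kappa)<\infty$ if $\kappa<\overline E$. Moreover, for every $\ep>0$,
\begin{equation}\label{e.shape}
\limsup_{N\to\infty}N^{1-d}\log\P\Big[\inf_{u\in\mathcal M(\kappa)}\int_{O_N}|f_N(\lfloor Nx\rfloor)-u(x)|\,dx>\ep\ \Big|\ E_N\le\kappa\Big]<0 .
\end{equation}
\end{theorem}

By Laplace's method, \eqref{e.macro} implies that, for every $t>0$,
\[
\lim_{N\to\infty}-N^{1-d}\log\E\big[e^{-tN^{d-1}E_N}\big]=\min_{u\in\mathcal A}\Big(t\,\ab\int_U|\nabla u|^2\,dx+\int_{J_u}\tau(\nu_u)\,d\H\Big).
\]
The right side is the Mumford--Shah functional~\cite{MS}, that is, Griffith's energy for antiplane brittle fracture~\cite{FM}. It arises here from a linear equation, and its surface term is entirely entropic.

The second theorem concerns deviations which vanish as $N\to\infty$. For a unit vector $\xi$, define the isoperimetric constant
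\begin{equation}\label{e.cstar}
c_*:=\inf\Big\{\S(\phi)\ :\ \ab\int_{\R^d}\big(1-|\xi+\nabla\phi|^2\big)\,dx\ge1\Big\},
\end{equation}
where $\phi$ ranges over the bounded, compactly supported elements of $SBV(\R^d)$.

\begin{theorem}[Moderate deviations and the nucleation threshold]\label{t.meso}
Consider the Dirichlet problem with $U=(0,1)^d$ and $g(x)=\xi\cdot x$, $|\xi|=1$, so that $\overline E=\ab$. Then $0<c_*<\infty$, and there are $C_1,C_2<\infty$ such that the following holds. Let $\delta=\delta_N\to0$ satisfy $\delta\ge N^{-1+\alpha}$ for some $\alpha>0$.
\begin{enumerate}
\item[(i)] If $\delta\ge N^{-\frac d{d+1}}(\log N)^{C_1}$, then
\[
-\log\P[E_N\le\ab-\delta]=(c_*+o(1))\,\delta^{\frac{d-1}d}N^{d-1}.
\]
\item[(ii)] If $\delta\le N^{-\frac d{d+1}}(\log N)^{C_1}$, then, for $N$ large,
\[
(\log N)^{-C_2}\delta^2N^d\le-\log\P[E_N\le\ab-\delta]\le C_2\delta^2N^d.
\]
\item[(iii)] In both cases, $-\log\P[E_N\ge\ab+\delta]\ge(\log N)^{-C_2}\delta^2N^d$ for $N$ large.
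\end{enumerate}
\end{theorem}

The rate in (i) is the cost of a crack of diameter of order $\delta^{1/d}N$. The two speeds $\delta^{(d-1)/d}N^{d-1}$ and $\delta^2N^d$ agree at $\delta=N^{-d/(d+1)}$, so (ii) shows that (i) is false when $\delta\ll N^{-d/(d+1)}$.

\smallskip

Qualitative homogenization on the cluster underlies the quenched invariance principles of Sidoravicius and Sznitman~\cite{SS}, Berger and Biskup~\cite{BB}, and Mathieu and Piatnitski~\cite{MP}. Rates of convergence were obtained in~\cite{AD,D} and by Dario and Gu~\cite{DG}. For uniformly elliptic coefficients, a macroscopic failure of homogenization has a volume order cost, see~\cite{AKM}. For conductances which are positive but degenerate, the stochastic integrability of the correctors was recently studied by Gloria and Qi~\cite{GQ}. These works give upper bounds on tails. To our knowledge, no large deviation rate had been identified for the conductance of percolation in any dimension $d\ge2$.

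Surface order large deviations are well understood for geometric observables, through the work of Pisztora~\cite{Pi} and the Wulff construction of Alexander, Chayes and Chayes~\cite{ACC}, Cerf~\cite{Ce} and Bodineau~\cite{Bo}. The closest analogues of Theorem~\ref{t.macro} concern maximal flows, and are due to Rossignol and Th\'eret~\cite{RT} and Dembin and Th\'eret~\cite{DT}. There the optimal surface does not interact with a bulk equation. The threshold in Theorem~\ref{t.meso} is the counterpart of the threshold for droplet formation in the planar Ising model, see Ioffe and Schonmann~\cite{IS} and Biskup, Chayes and Koteck\'y~\cite{BCK}. Griffith energies have also been derived as $\Gamma$-limits of networks of breakable springs, for instance by Braides and Piatnitski~\cite{BP}. In such models the environment is typical and the cost of a crack is built into the microscopic energy. The decoupling of bulk and surface terms in that theory is due to Giacomini and Ponsiglione~\cite{GP}.

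\smallskip

The proofs address three difficulties. First, we work on events of probability $e^{-cN^{d-1}}$, where the estimates of~\cite{AD,D} say nothing. Using Pisztora's renormalization, we extend functions across the closed bonds, in the spirit of the coarsening of~\cite{AD}. The gradient of the extension is controlled outside a set of bonds of surface order, which gives compactness in $SBV$.

Second, a jump of the limit does not force a closed surface, but only a surface with few open bonds. A union bound on their positions would lose a factor $\log N$. We instead resample a small fraction of all the bonds, a variant of the sprinkling of~\cite{ACCFR}. The rest of the surface estimate follows the covering scheme of~\cite{Ce,Bo}.

Third, in Theorem~\ref{t.meso} the effect of the crack is a vanishing fraction of the energy. By Marton's inequality~\cite{Ma}, the rare event contains an environment close in Hamming distance to a typical one. We expand the energy around the corrector of the \emph{typical} environment, to which the optimal estimates of~\cite{D} apply. The resulting error is negligible down to the threshold, up to logarithms. The sharp constant then comes from concentration-compactness~\cite{Li}.

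Our results concern the energy, and we do not discuss the pointwise tails of the corrector. They also leave open a logarithmic window around the threshold, where the analogy with~\cite{BCK} suggests the following.

\begin{conjecture}
There is $\sigma>0$ such that, if $\delta$ is of order $N^{-d/(d+1)}$,
\[
-\log\P[E_N\le\ab-\delta]\sim\min_{0\le t\le1}\Big(c_*(t\delta)^{\frac{d-1}d}N^{d-1}+\frac{(1-t)^2\delta^2N^d}{2\sigma^2}\Big).
\]
\end{conjecture}

\subsection{Notation and assumptions}

\subsubsection{Bonds and functions}
A bond $e=(x,x+\mathbf e_i)$ is \emph{open} if $\a(e)>0$ and \emph{closed} otherwise. We write $\nabla f(e)=\nabla_if(x)=f(x+\mathbf e_i)-f(x)$. A function $\theta$ on bonds is identified with the vector field $\theta_i(x)=\theta(x,x+\mathbf e_i)$, and $\curl\theta:=(\nabla_k\theta_i-\nabla_i\theta_k)_{i,k}$. It is \emph{divergence free} if $\sum\theta\nabla f=0$ for all finitely supported $f$. A vector $\xi$ is identified with a constant field, and $l_\xi(x):=\xi\cdot x$. The multilinear interpolation of $f$ on the unit cells of $\Zd$ is denoted by $\hat f$.

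For $W\subseteq\R^d$, let $\B(W)$ be the set of bonds with both endpoints in $W$, let $\B^+(W)$ be the set of those with at least one endpoint in $W$, and let $\partial_bW:=\B^+(W)\setminus\B(W)$. We set
\[
\En_R(f;W):=R^{2-d}\sum_{\B(RW)}\a|\nabla f|^2,\qquad
\sE(W,\xi):=\min\Big\{\sum_{\B^+(W)}\a|\nabla f|^2: f=l_\xi\text{ outside }W\Big\}.
\]
A \emph{lattice cube} of side $m\in\mathbb N$ is a set $z+(0,m)^d$ with $z\in\Zd$.

\subsubsection{Constants and exponents}
Constants $c,C$ depend on $d$ and on the law of $\a(e)$, and may depend on objects which are fixed in the argument at hand. They never depend on $N$, which is always assumed large. The symbol $\L$ stands for $(\log N)^C$, where $C$ depends only on $d$ and the law of $\a(e)$ and may change from line to line. We fix
\[
\beta:=\frac{d-1}d,\qquad q\in\Big(\frac{2d}{d+1},2\Big),\qquad q':=\frac q{q-1},\qquad q^*:=\frac{qd}{d-q}.
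\]
This choice ensures that $\beta q^*>2$ and $\beta q'<2$.

\subsection{Outline of the paper}
Section~\ref{s.prelim} collects the properties of the corrector, of $SBV$ functions and of the surface tension that we need. The extension operator is built in Section~\ref{s.ext}. Section~\ref{s.limits} describes the possible scaling limits of discrete functions, outside an event of prescribed surface order probability. Theorem~\ref{t.macro} is proved in Section~\ref{s.macro}. Section~\ref{s.release} contains the sharp estimate of the energy released by a crack, and Section~\ref{s.meso} the proof of Theorem~\ref{t.meso}.

\section{Preliminaries}\label{s.prelim}

\subsection{The corrector}
Let $\chi_\xi$ be the corrector on the infinite cluster $\mathscr C_\infty$, normalized to vanish at the first point of $\mathscr C_\infty$ closest to the origin, and let $w_\xi:=l_\xi+\chi_\xi$. On each finite cluster, we let $w_\xi$ be the value of $l_\xi$ at its lexicographically first vertex, and $\chi_\xi:=w_\xi-l_\xi$. The flux $j_\xi:=\a\nabla w_\xi$ is linear in $\xi$, stationary and divergence free. It is standard (see~\cite{BB,MP,AD}) that, for a scalar $\ab>0$,
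\begin{equation}\label{e.abar}
\E[j_\xi]=\ab\xi,\qquad\sum_{i=1}^d\E\big[\a|\nabla w_\xi|^2(0,\mathbf e_i)\big]=\ab|\xi|^2 .
\end{equation}
By~\cite[Theorem 1]{D}, there are $c,C>0$ such that, for $|\xi|\le1$ and $x,y\in\Zd$,
\[
\E\Big[\exp\Big(\Big(\frac{|\chi_\xi(x)-\chi_\xi(y)|\ind_{\{x,y\in\mathscr C_\infty\}}}{C\log^{1/2}(2+|x-y|)}\Big)^c\Big)\Big]\le2 .
\]
The diameter of a finite cluster and the distance from $0$ to $\mathscr C_\infty$ have exponential tails~\cite{Gr,PP}. Hence $j_\xi$ has moments of all orders and, for every $k$,
\begin{equation}\label{e.chi}
\P\Big[\max_{|\xi|\le1}\ \max_{|x|\le N^k}|\chi_\xi(x)|>(\log N)^{C(k)}\Big]\le N^{-k}.
\end{equation}

\subsection{Typical environments}
We use the following consequence of Marton's transportation inequality~\cite{Ma}. Given a set of $n$ bonds and two events $A,A'$ of positive probability, there are $\a\in A$ and $\a'\in A'$ which differ on at most
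\begin{equation}\label{e.marton}
\sqrt{n/2}\,\Big(\sqrt{-\log\P[A]}+\sqrt{-\log\P[A']}\Big)
\end{equation}
of these $n$ bonds.

\begin{lemma}\label{l.typical}
There are events $\mathcal T_N$, with $\P[\mathcal T_N]\to1$, on which the following holds for all $|\xi|\le1$.
\begin{enumerate}
\item[(i)] We have $|\chi_\xi|\le\L$ in $[-N^{d+2},N^{d+2}]^d$ and, for every $W\subseteq[-N^{d+1},N^{d+1}]^d$,
\[
\sE(W,\xi)=\sum_{\B^+(W)}\a|\nabla w_\xi|^2+O(\L|\partial_bW|).
\]
\item[(ii)] For every lattice cube $\square\subseteq[-N^{d+1},N^{d+1}]^d$ of side $m$, $\sE(\square,\xi)=\ab|\xi|^2m^d+O(\L m^{d-1})$. The same estimate holds for $\E[\sE(\square,\xi)]$.
\item[(iii)] For every field $\theta$ supported in $[-2N,2N]^d$,
\[
\Big|\sum(j_\xi-\ab\xi)\theta\Big|\le\L\big(\|\curl\theta\|_{\ell^1}+N^{-d}\|\theta\|_{\ell^1}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the complement of the event in~\eqref{e.chi}, with $k=k(d)$ large.

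\textit{Step 1.} We prove (i) on $T$. The competitor
\begin{equation}\label{e.comp}
w:=w_\xi\ind_W+l_\xi\ind_{W^c}
\end{equation}
satisfies $|\nabla w|\le\L$ on all bonds, and gives the upper bound. Since $j_\xi$ is divergence free, every function $F$ which is bounded by $\L$ at the outer endpoints of $\partial_bW$ satisfies
\begin{equation}\label{e.bdry}
\sum_{\B^+(W)}j_\xi\nabla F=\sum_{\B^+(W)}j_\xi\nabla(F\ind_{W^c})=O(\L|\partial_bW|).
\end{equation}
The lower bound follows from $\a|\nabla f|^2\ge\a|\nabla w_\xi|^2+2j_\xi\nabla(f-w_\xi)$ and~\eqref{e.bdry}.

\textit{Step 2.} Taking expectations in (i), and using the moments of $j_\xi$ on $T^c$, gives the estimate of $\E[\sE(\square,\xi)]$. If $\a\in T$ and $\a'$ differs from $\a$ on $D$ bonds of $\B^+(\square)$, the competitor~\eqref{e.comp} shows that
\begin{equation}\label{e.lip}
\sE(\square,\xi)(\a')\le\sE(\square,\xi)(\a)+\L(D+m^{d-1}).
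\end{equation}
Let $x_-$ and $x_+$ be the lower and upper $2N^{-k}$-quantiles of $\sE=\sE(\square,\xi)$. Apply~\eqref{e.marton} to $\{\sE\le x_-\}\cap T$ and $\{\sE\ge x_+\}$. By~\eqref{e.lip}, $x_+-x_-\le\L(m^{d/2}+m^{d-1})\le\L m^{d-1}$. Since $0\le\sE\le Cm^d$, it follows that $\sE$ is within $\L m^{d-1}$ of its mean, except with probability $4N^{-k}$. A union bound over the cubes, and over finitely many $\xi$ which determine a quadratic form, gives (ii).

\textit{Step 3.} By~\eqref{e.bdry} with $F=\chi_{\xi'}$, the sums of $\a\nabla w_\xi\nabla w_{\xi'}$ and of $j_\xi\xi'$ over $\B^+(\square)$ differ by $O(\L m^{d-1})$. Let $h_m(x)$ be the average of $j_\xi-\ab\xi$ over $x+[0,m)^d$. By (i), (ii) and polarization, $|h_m(x)|\le\L/m$ whenever $m+|x|\le CN^d$. As $h_m$ is divergence free,
\[
\sum_{x,i}\big(h_{m,i}(x-\mathbf e_k)-h_{m,i}(x)\big)\theta_i(x)=\sum_{x,i}h_{m,i}(x)\big(\nabla_k\theta_i-\nabla_i\theta_k\big)(x).
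\]
So a unit translation of $h_m$ changes $\sum h_m\theta$ by at most $\L m^{-1}\|\curl\theta\|_{\ell^1}$. The field $h_{2m}$ is an average of translates of $h_m$ by at most $dm$ steps. Therefore $|\sum(h_{2m}-h_m)\theta|\le\L\|\curl\theta\|_{\ell^1}$. Summing over dyadic $m$ up to $N^d$ gives (iii).
\end{proof}

\subsection{A local energy inequality}
A lattice cube $\square$ of side $M$ is called \emph{$\ep$-homogenized} if, for every $f$ and $\xi$,
\begin{equation}\label{e.homog}
M^{-d}\sum_{\B(\square)}\a|\nabla f|^2\ge\ab\fint_\square\big(2\xi\cdot\nabla\hat f-|\xi|^2\big)-\ep\Big(|\xi|^2+|\xi|\Big(\fint_\square|\nabla\hat f|^q\Big)^{1/q}\Big).
\end{equation}
This event depends only on the bonds of $\B(\square)$.

\begin{lemma}\label{l.homog}
For every $\ep>0$, the probability that $(0,M)^d$ is $\ep$-homogenized tends to $1$ as $M\to\infty$.
\end{lemma}

\begin{proof}
We may take $|\xi|=1$ and $\fint_\square\hat f=0$. Let $n:=(\fint_\square|\nabla\hat f|^q)^{1/q}$. Fix $\eta\in C_c^\infty((0,1)^d;[0,1])$ and set $\eta_M:=\eta(\cdot/M)$. We evaluate functions on bonds by averaging over the two endpoints. Then
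\[
\a|\nabla f|^2\ge2\eta_Mj_\xi\nabla f-\a|\nabla w_\xi|^2,\qquad
\sum\eta_M(j_\xi-\ab\xi)\nabla f=-\sum f\,(j_\xi-\ab\xi)\nabla\eta_M .
\]
By Rellich's theorem, the functions $(Mn)^{-1}\hat f(M\cdot)$ lie in a fixed compact subset of $L^q((0,1)^d)$. By the ergodic theorem, almost surely, the rescaled fields $j_\xi-\ab\xi$ converge weakly to $0$ in $L^{q'}$, and the average of $\a|\nabla w_\xi|^2$ converges to $\ab$. So the last sum is $o(M^d)n$, uniformly in $f$ and $\xi$. Finally, $M^{-d}\sum\eta_M\xi\nabla f$ differs from $\fint_\square\xi\cdot\nabla\hat f$ by at most $C(\|1-\eta\|_{L^{q'}}+o(1))n$. It remains to choose $\eta$ close to $1$.
\end{proof}

\subsection{Functions of bounded variation}
We use three results on $SBV$.

\smallskip
\textbf{(S1)} (Ambrosio; \cite[Theorems 4.7, 4.8 and 5.22]{AFP}.) If $\|u_n\|_{L^\infty}$, $\|\nabla u_n\|_{L^q}$ and $\H(J_{u_n})$ are bounded, then a subsequence converges in $L^1_{\rm loc}$ to some $u\in SBV_{\rm loc}$, and $\nabla u_n\rightharpoonup\nabla u$ in $L^q$. Since $\tau$ is a norm, $\S(u)\le\liminf\S(u_n)$.

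\smallskip
\textbf{(S2)} (De Giorgi, Carriero and Leaci; \cite[Theorem 4.14 and Remark 4.15]{AFP}.) Let $W$ be a cube of side $3$, and let $v\in SBV(W)$ have median $m$. If $\H(J_v)\le c(d)$, there is a truncation $\overline v$ of $v$ with $\|\overline v-m\|_{L^{q^*}}\le C\|\nabla v\|_{L^q}$ and $|\{v\ne\overline v\}|^\beta\le C\H(J_v)$. Since $\beta q^*>2$, it follows that, for all $t>0$,
\begin{equation}\label{e.DCL}
|\{x\in W:|v-m|>t\}|^\beta\le C\big(\H(J_v)+t^{-2}\|\nabla v\|_{L^q}^2\big).
\end{equation}

\smallskip
\textbf{(S3)} (Cortesani and Toader~\cite[Theorem 3.1 and Remark 3.2]{CT}.) Let $V$ be bounded and Lipschitz, and let $\phi\in SBV(V)$ be bounded, with $\nabla\phi\in L^2$ and $\H(J_\phi)<\infty$. There are uniformly bounded $\phi_n\to\phi$ in $L^1$ with $\nabla\phi_n\to\nabla\phi$ in $L^2$ and $\limsup\S(\phi_n)\le\S(\phi)$. Up to an $\H$-null set, $J_{\phi_n}$ is the intersection with $V$ of a finite union of $(d-1)$-simplices, and off this union $\phi_n$ is smooth with bounded derivatives.

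\subsection{The surface tension}\label{ss.tension}
Let $Q$ be a cube of any orientation, with center $x$ and a distinguished face normal $\nu$, and let $H_Q(y):=\ind_{\{(y-x)\cdot\nu>0\}}$. If $\omega:\Zd\to\{0,1\}$ equals $H_Q$ outside $Q$, we call $\{e\in\B^+(Q):\nabla\omega(e)\ne0\}$ a \emph{cut} of $Q$. Let $\mathsf C(Q)$ be the event that some cut of $Q$ consists of closed bonds. The surface tension is
\begin{equation}\label{e.tau}
\tau(\nu):=\lim_{r\to\infty}-r^{1-d}\log\P[\mathsf C(Q)],
\end{equation}
where the limit is uniform over the cubes $Q$ of side $r$ and normal $\nu$.

We recall the gluing construction behind~\eqref{e.tau}, which we use again later. Let $Q$ have side $r$, and let $H$ be a hyperplane with the same normal. Tile $H$ by squares of side $r+C$ aligned with $Q$. On finitely many squares, place disjoint integer translates of $Q$, centered within distance $C$ of the centers of the squares. Suppose that $\mathsf C$ occurs for each translate. Let $\omega$ be the corresponding function inside each translate, and the indicator of the half-space bounded by $H$ elsewhere. An open bond with $\nabla\omega\neq0$ then has an endpoint which lies outside the translates and within distance $C$ of $H$. Each occupied square carries at most $Cr^{d-2}$ bonds with such an endpoint, which we call its \emph{seam}. By the Harris inequality, with $n$ occupied squares,
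\begin{equation}\label{e.glue}
\P[\mathsf C\text{ occurs for all translates and all seams are closed}]\ge\big(\P[\mathsf C(Q)]\,e^{-Cr^{d-2}}\big)^n .
\end{equation}
Filling the central section of a much larger cube in this way proves that the limit~\eqref{e.tau} exists. It is the surface tension of the Wulff construction, and its homogeneous extension is a norm when $\p_c<\p<1$; see~\cite[Chapter 11]{Ce}, and~\cite{ACC} for $d=2$.

\section{Extension across the closed bonds}\label{s.ext}

Partition $\Zd$ into blocks $B_i=L_0i+[0,L_0)^d$, $i\in\Zd$. In this section distances are measured in the sup norm, and two blocks are $*$-adjacent if their indices are at distance $1$. A vertex is \emph{big} if its open cluster has diameter at least $L_0$. The block $i$ is \emph{good} if $B_i$ contains a big vertex, and any two big vertices of $\bigcup_{|j-i|\le1}B_j$ are joined by an open path in $\bigcup_{|j-i|\le2}B_j$. Otherwise it is \emph{bad}. In each good block we select a big vertex $z_i$.

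By~\cite{Pi,PP} (see also~\cite[Section 7.4]{Gr}), the probability of being good tends to $1$ as $L_0\to\infty$. These events have a bounded range of dependence. Given a small $\ep_0(d)$, we may therefore fix $L_0$ so that
\begin{equation}\label{e.peierls}
\P[\text{all the blocks of }S\text{ are bad}]\le\ep_0^{|S|}\quad\text{for every finite }S .
\end{equation}

A \emph{bad cluster} is a $*$-connected component of bad blocks. It is \emph{small} if its diameter is at most $(\log N)^2$, and \emph{large} otherwise. The \emph{hull} of a small cluster is its union with the finite nearest-neighbor components of its complement. A good block which belongs to no hull is \emph{free}. A vertex is \emph{damaged} if its block is within distance $2$ of a large cluster. The \emph{crack} $\mathcal K$ is the set of closed bonds with a damaged endpoint.

For a vertex $x$, let $\rho(x):=10L_0(1+n)$, where $n$ is the largest diameter of a hull within distance $2$ of the block of $x$, with $n=0$ if there is none. Then $\rho(x)\le\L$, and $\rho(x)$ depends only on the bonds within distance $\L$ of $x$. By~\eqref{e.peierls}, it has an exponential tail, uniformly in $N$.

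\begin{lemma}[Extension]\label{l.ext}
There is a set of open clusters, called \emph{anchored}, and a linear map $f\mapsto\tilde f$ on functions on $\Zd$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\tilde f=f$ on the anchored clusters. Every other cluster has diameter at most $\L$ or consists of damaged vertices, and $\tilde f$ is constant on it.
\item[(ii)] For each $x$, either $\tilde f(x)=f(y)$ for some $y$ with $|y-x|\le\L$, or $x$ is damaged and $\tilde f(x)=0$.
\item[(iii)] If $e\notin\mathcal K$ and $x$ is an endpoint of $e$, then $|\nabla\tilde f(e)|\le\sum_{e'}|\nabla\tilde f(e')|$, where the sum runs over the open bonds within distance $\rho(x)$ of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1. Hulls.} We begin with an observation. If a block is neither in a bad cluster $S'$ nor $*$-adjacent to it, then this block and all its $*$-neighbors lie in a single nearest-neighbor component of $\Zd\setminus S'$.

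Let $H$ be the hull of $S$, and assume that it is maximal for inclusion. Let $\partial H$ be the set of blocks outside $H$ which are $*$-adjacent to $H$. By the observation, each $j\in\partial H$ is $*$-adjacent to $S$, and is therefore good. The set $\partial H$ is connected by~\cite[Lemma 2.23]{Ke}. Suppose that $j\in\partial H$ belongs to the hull $H'$ of another cluster $S'$. The observation, applied to the blocks of $S$, shows that $S\cup\{j\}$ lies in a finite component of $\Zd\setminus S'$. Then $H\subsetneq H'$, a contradiction. Hence $\partial H$ is a connected set of free blocks.

It follows that each block is free, or lies in a unique maximal hull, or lies in a large cluster, and that these cases exclude each other. Set $\pi(i):=z_i$ if $i$ is free. If $i$ lies in a maximal hull $H$, set $\pi(i):=z_j$ for a block $j\in\partial H$ which depends only on $H$. If $i$ and $i'$ are $*$-adjacent and lie in no large cluster, then $\pi(i)$ and $\pi(i')$ are joined by an open path. This path stays within two blocks of $i$ if both are free, and within two blocks of $\partial H$ if one of them lies in $H$.

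\textit{Step 2. Definition of $\tilde f$.} An open cluster is anchored if it contains $z_j$ for some free block $j$. In every other cluster we choose a vertex, with block $i$. On this cluster we set $\tilde f:=0$ if $i$ lies in a large cluster, and $\tilde f:=f(\pi(i))$ otherwise. A cluster of diameter at least $L_0$ which meets a free block is anchored. So an unanchored cluster has diameter less than $L_0$, or lies in a single maximal hull, or lies in a single large cluster. This gives (i) and (ii).

\textit{Step 3. Proof of (iii).} We may assume that $e$ is closed, so that its endpoints are not damaged. Let $x$ be one of them and $i$ its block. If the cluster of $x$ is not anchored, then $\tilde f(x)=\tilde f(\pi(i'))$ for some $i'$ with $|i'-i|\le1$. If it is anchored, then $x$ is big, and it is joined to $\pi(i)$. This is clear if $i$ is free. If $i\in H$, we follow an open path from $x$ until it leaves $H$, and then move along $\partial H$. By Step 1, the values of $\tilde f$ at the endpoints of $e$ are thus its values at the two ends of an open path, which stays within distance $\rho(x)$ of $x$.
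\end{proof}

\section{Scaling limits in rare environments}\label{s.limits}

In this section $R=R_N$ is an integer with $N^\alpha\le R\le N$, for some fixed $\alpha>0$. It is the scale of the cracks. We work inside $\mathbb B_N:=[-N^2,N^2]^d$. For $f:\Zd\to\R$, set
\[
\|f\|_W:=\Big(R^{q-d}\sum_{\B(RW)\setminus\mathcal K}|\nabla f|^q\Big)^{1/q}.
\]
A unit cell of $\Zd$ is \emph{cracked} if one of its edges belongs to $\mathcal K$. We define $[f](x):=0$ if $Rx$ lies in a cracked cell, and $[f](x):=\hat f(Rx)$ otherwise. Then $[f]\in SBV_{\rm loc}$, and it jumps only on the boundaries of the rescaled cracked cells.

Consider environments $\a_N$, functions $f_N$ and points $z_N\in\Zd$ with $R|z_N|=O(N)$, defined for infinitely many $N$. We say that $(f_N)$ is \emph{tame} around $z_N$ in an open set $V$ if, for every $W\Subset V$, both $\|f_N\|_{z_N+W}$ and $\sup_{R(z_N+W)}|f_N|$ are bounded in $N$. A limit of $[f_N](z_N+\cdot)$ in $L^1_{\rm loc}(V)$ is then called a \emph{profile}.

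\begin{proposition}\label{p.limits}
Let $0<s'<s$. There are events $\G_N$ with $\P[\G_N^c]\le\exp(-s'R^{d-1})$ on which:
\begin{enumerate}
\item[(i)] at most $CsR^{d-1}$ vertices of $\mathbb B_N$ are damaged, where $C$ does not depend on $s$;
\item[(ii)] if $RW\subseteq\mathbb B_N$, then $\|\tilde f\|_W\le C\En_R(\tilde f;W^+)^{1/2}$ for every $f$, where $W^+$ is the $R^{-1/2}$-neighborhood of $W$ and $C$ depends on $W$ only through its diameter.
\end{enumerate}
Moreover, for every sequence $\a_N\in\G_N$:
\begin{enumerate}
\item[(iii)] every tame sequence has a profile $u\in SBV_{\rm loc}(V)$ along a subsequence, and $u$ is also the limit of $f_N(\lfloor R(z_N+\cdot)\rfloor)$;
\item[(iv)] along this subsequence, $\ab\int_W|\nabla u|^2\le\liminf\En_R(f_N;z_N+W)$ for every open $W\subseteq V$;
\item[(v)] if $u^1,\dots,u^n$ are profiles, along a common subsequence, around points $z_N^1,\dots,z_N^n$ whose mutual distances tend to infinity, then $\sum_k\S(u^k)\le s$.
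\end{enumerate}
\end{proposition}

\begin{proof}
We define $\G_N$ by four conditions, one in each of Steps 1 to 4.

\textit{Step 1. The size of the crack.} Let $S$ be the union of the large clusters which come within two blocks of $\mathbb B_N$. If $|S|=n$, then $S$ has at most $n(\log N)^{-2}$ components. Choosing a root, a size and a shape for each of them leaves at most $C(d)^n$ possibilities for $S$. By~\eqref{e.peierls}, $\P[|S|>sR^{d-1}]\le2\exp(-2sR^{d-1})$. We require $|S|\le sR^{d-1}$. This gives (i), and $\mathcal K$ has at most $KR^{d-1}$ bonds in $\mathbb B_N$, with $K=Cs$. Statement (iii) follows from this bound and (S1).

\textit{Step 2. The gradient estimate.} Let $k:=2q(d+1)/(2-q)$. We require $\sum\rho^k\le CR^d$ on every cube $R(z+[0,1)^d)$, $z\in\Zd$, which meets $\mathbb B_N$. Split each sum into $\L$ sums of independent variables bounded by $\L$. Hoeffding's inequality shows that the requirement fails with probability at most $N^C\exp(-R^d/\L)$. By Lemma~\ref{l.ext}(iii), if $e\in\B(RW)\setminus\mathcal K$ has endpoint $x$,
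\[
|\nabla\tilde f(e)|\le C\rho(x)^{d+1}\sum_{e'\in\B(RW^+)}(1+\dist(x,e'))^{-d-1}\,\a(e')^{1/2}|\nabla\tilde f(e')| .
\]
The inequalities of H\"older and Young give (ii).

\textit{Step 3. The bulk energy.} For each integer $n$, use Lemma~\ref{l.homog} to choose $M_n$ such that a cube of side $M_n$ is $\frac1n$-homogenized with probability at least $1-\frac1n$. Tile $\R^d$ by lattice cubes of side $M_n$. We require that the tiles which are not $\frac1n$-homogenized cover a fraction at most $\frac2n$ of each cube of Step 2. By independence, this fails with probability at most $N^C\exp(-c_nR^d)$. We may therefore impose it for all $n\le n_N$, where $n_N\to\infty$ slowly, outside an event of probability $\exp(-R^{d-1/2})$.

To prove (iv), let $P\in C_c(W;\R^d)$ and $v_N:=[f_N](z_N+\cdot)$. On each homogenized tile without a cracked cell, apply~\eqref{e.homog} with $\xi$ equal to $R^{-1}$ times the value of $P$ at the rescaled center of the tile. After rescaling, the other tiles cover a part of the support of $P$ of volume at most $C/n+o(1)$. Since $\nabla v_N$ is locally bounded in $L^q$,
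\[
\En_R(f_N;z_N+W)\ge\ab\int\big(2P\cdot\nabla v_N-|P|^2\big)-Cn^{-1/q'}-o(1).
\]
Let $N\to\infty$, then $n\to\infty$, and take the supremum over $P$.

\textit{Step 4. Almost closed cuts.} Let $\ep_1>0$ be small. Call a family of at most $\log N$ cubes $Q_i\subseteq\mathbb B_N$ \emph{expensive} if their mutual distances exceed $2$ and $\prod_i\P[\mathsf C(Q_i)]\le\exp(-sR^{d-1})$. We require that no expensive family has cuts whose union $\Gamma$ satisfies
\begin{equation}\label{e.almost}
|\Gamma|\le(K+1)R^{d-1},\qquad|\{e\in\Gamma:e\text{ is open}\}|\le\ep_1R^{d-1}.
\end{equation}
Fix an expensive family, and let $A$ be the event that such a $\Gamma$ exists. Resample each bond independently with probability $\ep_1$. The new environment has law $\P$. Given an old environment in $A$, all the bonds of $\Gamma$ are closed in the new one with probability at least
\[
(1-\ep_1)^{(K+1)R^{d-1}}\big(\ep_1(1-\p)\big)^{\ep_1R^{d-1}}\ge\exp\big(-\tfrac12(s-s')R^{d-1}\big),
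\]
if $\ep_1$ is small enough. In that case all the events $\mathsf C(Q_i)$ occur, and they are independent. Hence $\P[A]\le\exp(-\frac12(s+s')R^{d-1})$.

The cuts of a cube are determined by the traces of $2d+1$ half-spaces on a set of at most $N^C$ lattice points, and there are at most $N^C$ such traces. So there are at most $\exp(C\log^2N)$ different events $A$. A union bound completes the proof that $\P[\G_N^c]\le\exp(-s'R^{d-1})$.

\textit{Step 5. The surface energy.} We prove (v) for one profile $u$, with $z_N=0$. For several profiles one takes the union of the families of cubes constructed below.

Suppose that $\S(u)>s$. There are $\gamma>0$ and a compact subset of $J_u$, of cost larger than $s$, on which the traces satisfy $|u^+-u^-|\ge\gamma$. Let $\ep>0$ be small. In the rest of this step, $C$ does not depend on $\ep$. By the rectifiability of $J_u$ and Morse's covering theorem~\cite[Theorem 5.51]{AFP}, there are finitely many disjoint closed cubes $Q_i$, centered at points $x_i$ of this compact set, with normals $\nu_i=\nu_u(x_i)$ and sides $r_i\le\ep$, such that
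\[
\sum_i\tau(\nu_i)r_i^{d-1}>s,\qquad\sum_ir_i^{d-1}\le C,\qquad\fint_{Q_i}\big|u-u_i^--(u_i^+-u_i^-)H_{Q_i}\big|\le\ep^2,
\]
where $u_i^\pm:=u^\pm(x_i)$. By~\eqref{e.tau}, the family $(RQ_i)$ is expensive for $N$ large.

Let $h_i$ be the truncation to $[0,1]$ of $(f_N-u_i^-)/(u_i^+-u_i^-)$, and let $H_i:=H_{RQ_i}$. Let $\eta_i$ be a cutoff which vanishes outside $RQ_i$, equals $1$ at distance more than $\ep r_iR$ from its complement, and satisfies $|\nabla\eta_i|\le C/(\ep r_iR)$. Put $F_i:=\eta_ih_i+(1-\eta_i)H_i$. Then
\[
|\nabla F_i|\le\gamma^{-1}|\nabla f_N|+(1-\eta_i)|\nabla H_i|+|\nabla\eta_i|\,|h_i-H_i| .
\]
We sum over $i$ and over $\B^+(RQ_i)\setminus\mathcal K$. The cubes $Q_i$ have total volume at most $C\ep$. By tameness and H\"older's inequality, the first term contributes at most $C\ep^{1/q'}R^{d-1}$. For $N$ large, each of the other two contributes at most $C\ep R^{d-1}$.

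By the coarea formula, there is $t\in(0,1)$ such that the cuts defined by the functions $\ind_{\{F_i>t\}}$ contain at most $C\ep^{1/q'}R^{d-1}$ bonds outside $\mathcal K$. The bonds of $\mathcal K$ are closed, and there are at most $KR^{d-1}$ of them. So these cuts satisfy~\eqref{e.almost} when $\ep$ is small. This contradicts $\a_N\in\G_N$.
\end{proof}

\section{Large deviations of the energy}\label{s.macro}

\begin{proof}[Proof of Theorem~\ref{t.macro}]
Step 1 concerns the rate function, Steps 2 and 3 prove the two bounds in~\eqref{e.macro}, and Step 4 proves~\eqref{e.shape}. Throughout, $R=N$.

\textit{Step 1. The rate function.} The function $g\ind_{V\setminus U}$ shows that $I(\kappa)<\infty$, and the minimum in~\eqref{e.I} is attained by (S1). If $I(\kappa)=0$, a minimizer belongs to $H^1(V)$, so $\kappa\ge\overline E$. If $\D(u)>0$, we can strictly decrease $\D$, at an arbitrarily small cost in $\S$, by setting $u=0$ on a small ball. Hence
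\begin{equation}\label{e.strict}
I(\kappa)=\inf\{\S(u):u\in\mathcal A,\ \D(u)<\kappa\}.
\end{equation}

\textit{Step 2. The upper bound.} Let $0<s'<s$. Suppose that, for infinitely many $N$, some $\a_N\in\G_N$ satisfies $E_N\le\kappa$. Choose $f_N$ with $|f_N|\le\sup_V|g|$ and extend it by zero outside $NV$. By Lemma~\ref{l.ext}(i), $\En_N(\tilde f_N;U)\le\kappa$ and $\En_N(\tilde f_N;V)\le C$. By Proposition~\ref{p.limits}, the sequence $(\tilde f_N)$ is tame in $V$ and has a profile $u$ with
\begin{equation}\label{e.profile}
\D(u)\le\kappa,\qquad\S(u)\le s .
\end{equation}
Lemma~\ref{l.ext}(ii) shows that $u\in\mathcal A$, and so $s\ge I(\kappa)$. Consequently, if $s<I(\kappa)$, then $\{E_N\le\kappa\}\subseteq\G_N^c$ for all large $N$. This is the upper bound in~\eqref{e.macro}.

\textit{Step 3. The lower bound.} By~\eqref{e.strict}, it suffices to show that
\begin{equation}\label{e.lower}
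\liminf_{N\to\infty}N^{1-d}\log\P[E_N\le\kappa]\ge-s
\end{equation}
whenever some $u\in\mathcal A$ has $\D(u)<\kappa$ and $\S(u)<s$.

We first simplify $u$. Transport $u-g$ for a short time by the flow of a smooth vector field which preserves $V$ and points strictly into $U$ along $\partial U\cap V$. The result vanishes near $V\setminus U$. Apply (S3) to it, and multiply by a cutoff which equals $1$ on its support and vanishes near $V\setminus U$. We obtain a bounded function, again called $u$, with $\D(u)<\kappa$ and $u=g$ near $V\setminus U$. It is smooth, with bounded gradient, outside finitely many flat faces $P_j$. These lie in distinct hyperplanes $H_j$ with normals $\nu_j$, and $\sum_j\tau(\nu_j)\H(P_j)<s$. Let $\Sigma$ be the union of the relative boundaries of the $P_j$ and of the sets $H_i\cap H_j\cap\overline V$, $i\ne j$.

Fix a large $r$, and then $r'$ much larger than $r$. In each hyperplane $NH_j$, perform the construction of Section~\ref{ss.tension} with a cube of side $r$, occupying the squares within distance $10dr$ of $NP_j$. Let $A_N$ be the event that all the corresponding events in~\eqref{e.glue} occur, and that the $O(N^{d-2})$ bonds within distance $r'+1$ of $N\Sigma$ are closed. By~\eqref{e.tau}, \eqref{e.glue} and the Harris inequality, $\P[A_N]\ge\exp(-sN^{d-1})$.

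On $A_N$, let $\omega_j$ be the function associated with $NH_j$. Define $f(x):=u(x/N)$, with the following exception. If $x\in NU$ is within distance $2r$ of $NP_j$ and at distance more than $r'$ from $N\Sigma$, then $f(x)$ is the trace of $u$ at the projection of $x/N$ on $P_j$, taken on the side indicated by $\omega_j(x)$. Since $\omega_j$ is constant along the open bonds in this region, $|\nabla f|\le C/N$ on every open bond of $NV$.

It remains to correct $f$ in the bulk. Choose finitely many cubes $\square_i\Subset U\setminus\bigcup_jP_j$, with disjoint closures, which cover $U$ up to volume $\ep$ and on which $|\nabla u-\xi_i|\le\ep$ for some vectors $\xi_i$. Round each $N\square_i$ to a lattice cube, and add to $f$ there the function $N^{-1}(f_i-l_{\xi_i})$, where $f_i$ is a minimizer for $\sE(N\square_i,\xi_i)$. This shows that, on $A_N$,
\[
E_N\le N^{-d}\sum_i\sE(N\square_i,\xi_i)+C\ep+o(1),
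\]
with $C$ independent of $\ep$. The sum is independent of $A_N$. By Lemma~\ref{l.typical}(ii), the right side is at most $\D(u)+C\ep$ with probability tending to $1$. Taking $\ep$ small gives~\eqref{e.lower}.

\textit{Step 4. The conditioned potential.} Let $B_N$ be the event that $E_N\le\kappa$ and that the infimum in~\eqref{e.shape} exceeds $\ep$. For $s>I(\kappa)$, let $s':=\frac12(s+I(\kappa))$. We claim that, for some such $s$, the event $B_N\cap\G_N$ is empty for all large $N$. Together with~\eqref{e.macro}, this implies~\eqref{e.shape}.

By Lemma~\ref{l.ext}(i), on $\G_N$ we have $\tilde f_N(\lfloor Nx\rfloor)=f_N(\lfloor Nx\rfloor)$ on $O_N$, outside a set of volume $\L/N$. If the claim fails, Step 2 therefore provides, for every $s>I(\kappa)$, a function $u_s\in\mathcal A$ which satisfies~\eqref{e.profile} and is at distance at least $\ep$ from $\mathcal M(\kappa)$ in $L^1(U)$. By (S1), a subsequence of $u_s$ converges to an element of $\mathcal M(\kappa)$ as $s\downarrow I(\kappa)$. This is a contradiction.
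\end{proof}

\section{Sharp estimate of the energy released by a crack}\label{s.release}

Optimizing over the multiples and the dilations of $\phi$, we see that $c_*$ is the best constant in
\begin{equation}\label{e.iso}
c_*^{\frac1{2\beta}}\,\Big|\ab\int\xi\cdot\nabla\phi\Big|\le\S(\phi)^{\frac1{2\beta}}\Big(\ab\int|\nabla\phi|^2\Big)^{\frac12}.
\end{equation}
The aim of this section is to prove that discrete functions satisfy the same inequality, with the same constant. These functions are neither uniformly bounded nor supported at scale $R$, so we first need a decomposition lemma. The compression of the range which it uses is related to Friedrich's compactness theorem~\cite{Fr}.

In this section, $Q$ ranges over the cubes $z+[0,1)^d$ with $z\in\Zd$, and $3Q$ and $9Q$ are the concentric cubes. We fix a smooth partition of unity $(\zeta_Q)$ made of translates of one function, with $\zeta_Q$ compactly supported inside $3Q$.

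\begin{lemma}\label{l.decomp}
There is $A_0>0$ such that the following holds. Let $v\in SBV(\R^d)$ be bounded and compactly supported, and set $e_Q:=\|\nabla v\|_{L^q(9Q)}$ and $A_Q:=\H(J_v\cap9Q)$. Assume that $\H(J_v)\le A_0$ and $\sum_Qe_Q^2\le C$. Then there is $b\in C_c^\infty(\R^d)$ with $|\nabla b|\le Ce_Q$ on $Q$. For every $\ep>0$ there are also $\Lambda\ge1$, independent of $v$, and a finite union of intervals $Y\subseteq\R$, of length at most $\Lambda$, such that the functions
\[
y:=v-b,\qquad h(t):=\int_0^t\ind_Y,\qquad\psi:=h(y)
\]
satisfy, for every $Q$,
\begin{gather}
|\{x\in Q:\dist(y(x),\R\setminus Y)<1\}|\le\ep,\label{e.d1}\\
\|\psi\|_{L^2}\le C\Lambda,\qquad\|\nabla y-\nabla\psi\|_{L^1}\le C\ep^c,\label{e.d2}\\
\Big|\int\nabla(\zeta_Q\psi)\Big|\le C\Lambda A_Q^c\,(A_Q+e_Q^2).\label{e.d3}
\end{gather}
The constants $c,C$ do not depend on $v$ or $\ep$.
\end{lemma}

\begin{proof}
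\textit{Step 1. The background.} Let $m_Q$ be a median of $v$ in $3Q$, and let $b:=\sum_Qm_Q\zeta_Q$. If $Q$ and $Q'$ are neighbors, then $3Q\cap3Q'$ has volume at least $1$. For $A_0$ small, \eqref{e.DCL} thus gives $|m_Q-m_{Q'}|\le C\|\nabla v\|_{L^q(3Q\cup3Q')}$. Therefore $|b-m_Q|+|\nabla b|\le Ce_Q$ on $3Q$, and
\begin{equation}\label{e.level}
|\{x\in3Q:|y|>t\}|^\beta\le C(A_Q+t^{-2}e_Q^2)\qquad\text{for all }t>0 .
\end{equation}
Let $\sigma:=\frac1{\beta q'}-\frac12>0$. By H\"older's inequality,
\begin{equation}\label{e.holder}
\int_E|\nabla y|\le Ce_Q\big(|E|^\beta\big)^{\frac12+\sigma}\qquad\text{for }E\subseteq3Q .
\end{equation}

\textit{Step 2. The set $Y$.} We first put in $Y$ a long interval $[-\Lambda_0,\Lambda_0]$, with $\Lambda_0=\Lambda_0(\ep)\ge2$. By~\eqref{e.level}, this ensures~\eqref{e.d1}, except in the cubes where $A_Q\ge c\ep^\beta$. There are at most $C\ep^{-\beta}$ of those.

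Let $Q$ be one of them. For $k\in\mathbb Z$, let $T_k$ be the piecewise affine function which equals $1$ on $[k-\frac12,k+\frac12]$ and $0$ outside $[k-1,k+1]$. At each point of $J_y$, at most four of the functions $T_k(y)$ jump, each by at most $1$. Hence $\sum_k\|T_k(y)\|_{BV(Q)}\le C$. By the Sobolev inequality, the volumes $\mu_k:=|\{x\in Q:|y-k|\le\frac12\}|$ satisfy $\sum_k\mu_k^\beta\le C$. So the indices with $\mu_k<c\ep^d$ have total volume at most $\ep$, and there are at most $C\ep^{-d}$ other indices. Adding $[k-2,k+2]$ to $Y$ for each of the latter gives~\eqref{e.d1}.

\textit{Step 3. Proof of~\eqref{e.d2}.} We have $|\psi|\le\min(|y|,\Lambda)$. Integrating~\eqref{e.level} gives $\int_Q\psi^2\le C\Lambda^2A_Q+Ce_Q^2$, which is summable. Moreover $\nabla y-\nabla\psi=\ind_{\{y\notin Y\}}\nabla y$. By~\eqref{e.holder}, \eqref{e.d1} and~\eqref{e.level} with $t=1$,
\[
\|\nabla y-\nabla\psi\|_{L^1}\le C\ep^{\beta\sigma}\sum_Qe_Q(A_Q+e_Q^2)^{1/2}\le C\ep^{\beta\sigma}.
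\]

\textit{Step 4. Proof of~\eqref{e.d3}.} The distributional derivative of a compactly supported function has total integral zero. In particular we may assume that $A_Q>0$. Let $\psi^t$ be the truncation of $\psi$ to $[-t,t]$. For the same reason, $|\int\nabla(\zeta_Q\psi^t)|\le2tA_Q$. The difference $\psi-\psi^t$ vanishes outside $\{|y|>t\}$. We take $t=e_QA_Q^{-\gamma}$ with $0<\gamma<\frac12$, or let $t\downarrow0$ if $e_Q=0$. By~\eqref{e.level} and~\eqref{e.holder},
\[
\Big|\int\nabla(\zeta_Q\psi)\Big|\le C\Big(e_QA_Q^{1-\gamma}+e_QA_Q^{\gamma(1+2\sigma)}+\Lambda A_Q^{2\gamma/\beta}\Big).
\]
For $\gamma$ close to $\frac12$, the first two exponents exceed $\frac12$ and the third exceeds $1$.
\end{proof}

Since $\int\nabla b=0$, the lemma with $\ep=1$ gives $|\int\nabla v|\le C$. By scaling, it follows that $c_*>0$. The function which equals $-l_\xi$ on a large ball and $0$ elsewhere shows that $c_*<\infty$.

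From now on we fix $s>0$ so small that, by Proposition~\ref{p.limits}(i), the rescaled cracked cells of $\mathbb B_N$ have total boundary area at most $A_0$ on $\G_N$. This is no restriction, since we are free to choose $R$.

\begin{proposition}\label{p.release}
As $N\to\infty$, uniformly over $\a\in\G_N$ and over the functions $\varphi$ supported in $(0,N)^d$,
\[
\Big|\ab\int\xi\cdot\nabla[\tilde\varphi]\Big|\le\Big((s/c_*)^{\frac1{2\beta}}+o(1)\Big)\,\En_R(\tilde\varphi;\R^d)^{\frac12}.
\]
\end{proposition}

\begin{proof}
Take any sequences $\a_N\in\G_N$ and $\varphi_N$ with $\En_R(\tilde\varphi_N;\R^d)\le1$, and set $v_N:=[\tilde\varphi_N]$. It suffices to prove that $\limsup|\ab\int\xi\cdot\nabla v_N|\le(s/c_*)^{1/(2\beta)}$, and we may pass to subsequences. By Lemma~\ref{l.ext}(ii) and Proposition~\ref{p.limits}(ii), Lemma~\ref{l.decomp} applies to $v_N$. Fix $\ep>0$, and let $b_N,y_N,Y_N,h_N,\psi_N$ be the objects which it provides.

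\textit{Step 1. A bounded modification.} Define on $\Zd$
\[
F_N:=b_N(\cdot/R)+h_N\big(\tilde\varphi_N-b_N(\cdot/R)\big).
\]
On every bond, $\nabla F_N$ is a convex combination of $\nabla\tilde\varphi_N$ and of the discrete gradient of $b_N(\cdot/R)$. Hence $F_N-b_N(z_N)$ is tame in $\R^d$ around any sequence $z_N$ with $R|z_N|=O(N)$.

In each cube $Q$, the rescaled cells which are cracked, or on which $y_N$ oscillates by more than a fixed amount, have total volume $o(1)$. This follows from the $L^q$ bound on $\nabla y_N$, and is uniform in $Q$. It implies that $[F_N]-b_N-\psi_N\to0$ in $L^1(Q)$. With~\eqref{e.d1}, it also implies that $\nabla F_N=\nabla\tilde\varphi_N$ except on a fraction $C\ep+o(1)$ of the bonds of each cube. Therefore
\begin{equation}\label{e.enF}
\En_R(F_N;\R^d)\le1+(C\ep+o(1))\sum_Qe_Q^2\le1+C\ep+o(1).
\end{equation}

\textit{Step 2. Extraction of the profiles.} Fix $\eta>0$. At most $C/\eta$ cubes have $A_Q\ge\eta$. Along a subsequence, all of them stay at bounded distance from finitely many points $z_N^1,\dots,z_N^n$ whose mutual distances tend to infinity. By (S1) and the Arzel\`a--Ascoli theorem, we may assume that
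\[
\psi_N(z_N^k+\cdot)\to\psi^k\ \text{in }L^1_{\rm loc},\qquad b_N(z_N^k+\cdot)-b_N(z_N^k)\to b^k\ \text{locally uniformly},
\]
with weak convergence of the gradients in $L^q_{\rm loc}$. Here $\psi^k\in L^2\cap L^\infty$, and $b^k$ is Lipschitz with $\nabla b^k\in L^2$. The functions $u^k:=b^k+\psi^k$ are profiles of $F_N-b_N(z_N^k)$. By~\eqref{e.enF} and Proposition~\ref{p.limits}(iv) and (v),
\begin{equation}\label{e.sums}
\sum_k\ab\int|\nabla u^k|^2\le1+C\ep,\qquad\sum_k\S(u^k)\le s .
\end{equation}

Let $Z_T$ be the sum of the $\zeta_Q$ over the cubes $Q\subseteq[-T,T]^d$. By~\eqref{e.d3}, the cubes with $A_Q<\eta$ contribute at most $C\Lambda\eta^c$ to $\sum_Q|\int\nabla(\zeta_Q\psi_N)|$. Using also~\eqref{e.d2}, we obtain, for all large $T$,
\begin{equation}\label{e.linear}
\limsup_{N\to\infty}\Big|\int\xi\cdot\nabla v_N\Big|\le\sum_k\Big|\int\xi\cdot\nabla(Z_T\psi^k)\Big|+C\Lambda\eta^c+C\ep^c .
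\end{equation}

\textit{Step 3. Conclusion.} Since $\psi^k$ and $\nabla\psi^k$ belong to $L^2$, we have $\nabla(Z_T\psi^k)\to\nabla\psi^k$ in $L^2$ as $T\to\infty$. Choose $b^k_T\in C_c^\infty$ with $\nabla b^k_T\to\nabla b^k$ in $L^2$. We apply~\eqref{e.iso} to $Z_T\psi^k+b^k_T$, whose jump set is contained in $J_{u^k}$. By the Cauchy--Schwarz inequality, \eqref{e.sums} and $\beta<1$,
\[
\limsup_{T\to\infty}\sum_k\Big|\ab\int\xi\cdot\nabla(Z_T\psi^k)\Big|\le\Big(\sum_k(\S(u^k)/c_*)^{\frac1\beta}\Big)^{\frac12}(1+C\ep)\le(s/c_*)^{\frac1{2\beta}}(1+C\ep).
\]
We insert this in~\eqref{e.linear}, let $\eta\to0$, and then let $\ep\to0$.
\end{proof}

\section{Moderate deviations of the energy}\label{s.meso}

In this section $\square:=(0,N)^d$ and $\sE:=\sE(\square,\xi)=N^dE_N$. We first compare a rare environment with a typical one.

\begin{lemma}\label{l.compare}
Let $\a\in\G_N$ and $\a'\in\mathcal T_N$ differ on at most $D$ bonds of $\B^+(\square)$, where $D\ge N^{d-1}$. Then
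\[
\ab N^d-\sE(\a)\le\Big(\big((s/c_*)^{\frac1{2\beta}}+o(1)\big)R^{\frac d2}+\L D^{\frac12}\Big)^2 .
\]
\end{lemma}

\begin{proof}
Let $w$ be the competitor~\eqref{e.comp} for $W=\square$, and let $j'$ be the flux $j_\xi$, both in the environment $\a'$. Let $f$ be a minimizer for $\sE(\a)$. Set $\varphi:=f-w$, and let $\tilde\varphi$ be its extension in the environment $\a$. By Lemma~\ref{l.ext}, $\tilde\varphi$ is supported within distance $\L$ of $\square$, and $\a\nabla\tilde\varphi$ vanishes outside $\B^+(\square)$. Put
\[
X:=\Big(\sum\a|\nabla\tilde\varphi|^2\Big)^{1/2},\qquad\theta:=\ind_{\mathcal K^c}\nabla\tilde\varphi .
\]
Lemma~\ref{l.ext}(iii) gives $\|\theta\|_{\ell^2}\le\L X$. Hence
\begin{equation}\label{e.small}
\sum_{e\in S}|\theta(e)|\le\L D^{1/2}X\qquad\text{for every set $S$ of at most $\L D$ bonds.}
\end{equation}

\textit{Step 1. Expansion of the energy.} On the anchored clusters, $w+\tilde\varphi=f$. On the others, $\nabla(w+\tilde\varphi)=\nabla w$. If an unanchored cluster is contained in $\square$ and touches no modified bond, then it is a finite cluster of $\a'$, and $w$ is constant on it. By Lemma~\ref{l.ext}(i) and Proposition~\ref{p.limits}(i), the remaining unanchored clusters contain at most $\L D$ bonds of $\B^+(\square)$. Since $|\nabla w|\le\L$, Lemma~\ref{l.typical}(i) and (ii) give
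\begin{equation}\label{e.expand}
\sE(\a)\ge\sum_{\B^+(\square)}\a|\nabla w+\nabla\tilde\varphi|^2-\L D\ge\ab N^d+2\sum_{\B^+(\square)}(\a\nabla w)\,\theta+X^2-\L D .
\end{equation}

\textit{Step 2. The linear term.} On the support of $\theta$, the fields $\ind_{\B^+(\square)}\a\nabla w$ and $j'$ are bounded by $\L$, and they differ on at most $\L D$ bonds. Next, $\curl\theta$ vanishes outside the cracked cells, and there are at most $CR^{d-1}\le CD$ of those. So~\eqref{e.small} gives $\|\curl\theta\|_{\ell^1}\le\L D^{1/2}X$. Finally, $\sum\xi\theta$ and $R^{d-1}\int\xi\cdot\nabla[\tilde\varphi]$ differ only through the edges of the cracked cells. Combining these three remarks with~\eqref{e.small} and Lemma~\ref{l.typical}(iii), we obtain
\[
\sum_{\B^+(\square)}(\a\nabla w)\,\theta=R^{d-1}\,\ab\int\xi\cdot\nabla[\tilde\varphi]+O(\L D^{1/2}X).
\]
By Proposition~\ref{p.release}, the first term on the right is at most $((s/c_*)^{1/(2\beta)}+o(1))R^{d/2}X$ in absolute value. We substitute this in~\eqref{e.expand} and minimize over $X$.
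\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.meso}]
Set $t:=\delta N^d$ and $A:=\{\sE\le\ab N^d-t\}$. The assumption on $\delta$ implies that $\L N^{d-1}=o(t)$.

\textit{Step 1. A general upper bound.} Let $0<s''<s'<s$, and suppose that $\P[A]\ge\exp(-s''R^{d-1})$. Then $\P[A\cap\G_N]\ge\exp(-sR^{d-1})$. We apply~\eqref{e.marton} to $A\cap\G_N$ and $\mathcal T_N$, and then Lemma~\ref{l.compare}. This gives
\begin{equation}\label{e.master}
(1-o(1))\,t^{\frac12}\le(1+o(1))\Big(\frac{sR^{d-1}}{c_*}\Big)^{\frac1{2\beta}}+\L\big(N^dR^{d-1}\big)^{\frac14}.
\end{equation}
Thus $\P[A]<\exp(-s''R^{d-1})$ whenever~\eqref{e.master} fails.

In case (i), let $\ep\in(0,1)$ and choose $R$ with $sR^{d-1}\sim(1-\ep)c_*t^\beta$. The ratio of the last term of~\eqref{e.master} to $t^{1/2}$ is at most $\L(N\delta^{(d+1)/d})^{-1/4}$. It tends to zero if $C_1$ is large, so~\eqref{e.master} fails. Letting $\ep\to0$ and $s''\to s$ gives $-\log\P[A]\ge(c_*-o(1))t^\beta$.

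In case (ii), choose $R$ with $s''R^{d-1}\sim2(\log N)^{-C_2}\delta^2N^d$. If $C_2$ is large, then both terms on the right of~\eqref{e.master} are $o(t^{1/2})$. This proves the first inequality in (ii). In both cases $R$ lies between a positive power of $N$ and $N$, as required in Section~\ref{s.limits}.

\textit{Step 2. The lower bound on $\P[A]$ in case (i).} Let $\ep>0$, and let $\phi$ be admissible in~\eqref{e.cstar}, with $\S(\phi)\le c_*+\ep$ and support in $(0,T)^d$ for some large $T$. Let $\square'$ be a lattice cube near the center of $\square$, of side $m:=\lceil(1+\ep)Tt^{1/d}\rceil=o(N)$. We apply Theorem~\ref{t.macro} in $\square'$, and test~\eqref{e.I} with the truncation of $l_\xi+T^{-1}\phi(T\cdot)$. This yields
\[
\P\big[\sE(\square',\xi)\le\ab m^d-(1+\ep)t\big]\ge\exp\big(-(c_*+\ep+o(1))(m/T)^{d-1}\big).
\]
Let $W:=\square\setminus\overline{\square'}$. Gluing minimizers gives $\sE\le\sE(\square',\xi)+\sE(W,\xi)+CN^{d-1}$, and the two energies on the right are independent. By Lemma~\ref{l.typical}(i) and (ii), $\sE(W,\xi)\le\ab(N^d-m^d)+\L N^{d-1}$ with probability tending to $1$. Hence $-\log\P[A]\le(c_*+C\ep+o(1))t^\beta$, which completes the proof of (i).

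\textit{Step 3. The lower bound on $\P[A]$ in case (ii).} Let $\P'$ be the law obtained from $\P$ by closing each bond independently with probability $\eta:=4\delta/\ab$. Using the minimizer of the original environment as a competitor, and Lemma~\ref{l.typical}(ii), we find
\[
\E'[E_N]\le(1-\eta)\E[E_N]\le\ab-2\delta .
\]
Markov's inequality gives $\P'[A]\ge\delta/\ab$. On a single bond, the density of $\P'$ with respect to $\P$ has second moment $1+\eta^2\p/(1-\p)$. By the Cauchy--Schwarz inequality, $\P[A]\ge c\delta^2\exp(-C\delta^2N^d)$. Since $\delta^2N^d\ge N^{2\alpha}$, this completes the proof of (ii).

\textit{Step 4. The upper tail.} Let $A':=\{\sE\ge\ab N^d+t\}$, and assume that $\P[A']>0$. By~\eqref{e.marton} applied to $\mathcal T_N$ and $A'$, together with~\eqref{e.lip} and Lemma~\ref{l.typical}(ii),
\[
t\le\L\Big(N^{d/2}\sqrt{-\log\P[A']}+N^{d-1}\Big).
\]
This is (iii), after increasing $C_2$.
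\end{proof}

\end{document}
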